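\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\sD}{\mathsf D}
\newcommand{\bd}{\mathbf d}

\title{Uniqueness of tangent flows at cylinders over\\ asymptotically conical shrinkers}
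\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness of multiplicity-one tangent flows of mean curvature flow modeled on
$\Sigma\times\R^d$, where $\Sigma$ is an asymptotically conical shrinker of any dimension and
codimension, provided that an explicit quadratic form on finitely many eigenspaces of $\Sigma$
is definite. The factor may be nonrigid and nonintegrable. For surfaces the condition concerns
a single eigenvalue, and it holds for every stable surface. No condition on $\Sigma$ is needed
at points where the singular set has no gaps. By the same obstruction, the product of the
Feldman--Ilmanen--Knopf shrinker with a Euclidean space is rigid among Ricci shrinkers.
\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction}\label{sec:introduction}

By Huisken's monotonicity formula~\cite{Hui90}, the parabolic dilations of a mean curvature
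flow about a point subconverge to self-similar shrinking flows~\cite{Ilm95}. Different
subsequences could in principle give different shrinkers, or the same shrinker in different
positions. The uniqueness problem for tangent flows is to exclude this.

For tangent flows of multiplicity one, Schulze~\cite{Sch14} treated closed shrinkers by Simon's
method~\cite{Sim83}. Colding--Minicozzi~\cite{CM15,CM23} treated round cylinders, and
Zhu~\cite{Zhu} treated cylinders over Abresch--Langer curves. The asymptotically conical case
is due to Chodosh--Schulze~\cite{CS21} for hypersurfaces and to Lee--Zhao~\cite{LZ24} in higher
codimension. The recent preprint~\cite{OAI} covers the first singular time of embedded surfaces
in $\R^3$, and Fang--Han~\cite{FH} cover certain static cones and cylinders over them.

In higher dimensions, a singular set of dimension $d$ is modeled on products
$\Sigma\times\R^d$. When $\Sigma$ is asymptotically conical, this product has neither a compact
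cross-section nor a smooth asymptotic cone, so none of these results applies. To our knowledge,
uniqueness has not been established for any such product with $d\ge1$ and $\Sigma$ nonflat.
These are the models studied here.

Let $\Sigma^m\subset\R^k$ be a smooth properly embedded shrinker without boundary,
\begin{equation}\label{eq:shrinker}
 \vec H+\tfrac12y^\perp=0,
\end{equation}
which is not a plane. We assume that $\Sigma$ is \emph{asymptotically conical}: as
$\epsilon\downarrow0$, the dilations $\epsilon\Sigma$ converge smoothly and with multiplicity
one, on compact subsets of $\R^k\setminus\{0\}$, to the cone over a closed embedded submanifold
of the unit sphere. The link may be empty, so closed shrinkers are included. For $d\ge0$ put
\[
 \Gamma:=\Sigma\times\R^d\subset\R^N,\qquad n:=m+d,\qquad N:=k+d,\qquad X=(y,x).
\]
Write $\rho:=(4\pi)^{-n/2}e^{-|X|^2/4}$, $F(\mu):=\int\rho\dd\mu$ and $\Theta:=F(\Gamma)$.
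The Jacobi operator of $\Sigma$ acts on normal fields by
\[
 L_\Sigma v=\Delta^\perp v-\tfrac12\nabla^\perp_{y^T}v+\tfrac12v+\langle A_{ij},v\rangle A_{ij}.
\]
Let $E_\lambda$ be the space of solutions of $L_\Sigma\psi=\lambda\psi$ in the Gaussian space
$L^2$. The translation fields $\mathcal T:=\{a^\perp:a\in\R^k\}$ lie in $E_{1/2}$. For each
integer $j\ge1$ set
\begin{equation}\label{eq:radial-form}
 Q_j(\psi):=\int_\Sigma\bigl(|y|^2-2m+4j-4\bigr)|\psi|^2e^{-|y|^2/4},\qquad\psi\in E_{j/2}.
\end{equation}
Only finitely many of these spaces are nonzero. The form $Q_1$ always vanishes on $\mathcal T$,
by Lemma~\ref{lem:radial} below.

\begin{definition}\label{def:definite}
The shrinker $\Sigma$ has \emph{definite radial form} if there is a sign
$\varepsilon\in\{1,-1\}$ such that $\varepsilon Q_j(\psi)>0$ for every $j\ge1$ and every
$\psi\in E_{j/2}\setminus\mathcal T$.
\end{definition}

Let $\mathcal M=(\mathcal M_t)$ be an $n$-dimensional integral Brakke flow in $\R^N$, defined
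at least for $-1\le t<0$, whose slices satisfy
\begin{equation}\label{eq:area}
 \mathcal M_t(B_r(X))\le\Lambda r^n\qquad\text{for all }X,\ r.
\end{equation}
The rescaled flow $\mu_s$ is the dilation of $\mathcal M_{-e^{-s}}$ by the factor $e^{s/2}$.

\begin{definition}\label{def:gaps}
The flow has \emph{no gaps in dimension $d$} at $(0,0)$ if there is $\beta>0$ with the following
property. For every small $r>0$ there are points $(Z_l,t_l)$, $1\le l\le d$, with $|Z_l|\le r$
and $|t_l|\le r^2$, whose Gaussian densities are at least the density at $(0,0)$, and for which
the vectors $(Z_l/r,t_l/r^2)$ span a parallelepiped of $d$-volume at least $\beta$.
\end{definition}

\begin{theorem}[Uniqueness]\label{thm:main}
Suppose that one tangent flow of $\mathcal M$ at $(0,0)$ is $\sqrt{-t}\,\Gamma$, $t<0$, with
multiplicity one. Assume that at least one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
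\item $\Sigma$ has definite radial form;
\item $\mathcal M$ has no gaps in dimension $d$ at $(0,0)$.
\end{enumerate}
Then $\mu_s\to\Gamma$ smoothly on compact sets as $s\to\infty$. In particular, the factor
$\Sigma$ and the axis $\R^d$ do not depend on the sequence of scales.

Moreover, let $p\in(1,3/2]$ be the exponent in~\eqref{eq:exponent} and put
$\gamma:=(p-1)/(2-p)$. For large $s$, the flow contains the normal graph of a field $U_s$ with
\begin{equation}\label{eq:rate}
 |U_s|+|\nabla U_s|+|\nabla^2U_s|\le Ce^{|X|^2/100}s^{-\gamma}
 \quad\text{on }\Gamma\cap\{|X|^2\le6\gamma\log s\}.
\end{equation}
\end{theorem}

Neither alternative restricts the kernel $E_0$. If $m=2$, the weight in~\eqref{eq:radial-form}
is nonnegative for all $j\ge2$, so only the eigenvalue $1/2$ remains to be examined. Recall that
$\Sigma$ is \emph{$F$-stable} if $L_\Sigma\le0$ on the orthogonal complement of
$\R\vec H\oplus\mathcal T$. By~\cite{CM12}, stable shrinkers are the candidates for generic
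singularities.

\begin{corollary}[Two-dimensional factors]\label{cor:surfaces}
Let $m=2$. If $E_{1/2}=\mathcal T$, then multiplicity-one tangent flows modeled on
$\Sigma\times\R^d$ are unique, for every $d$. This applies to every $F$-stable $\Sigma$. It also
applies to the M\"obius shrinker of Lee--Wang~\cite{LW09},
\begin{equation}\label{eq:mobius}
 \bigl\{(e^{2i\theta}\cosh\sigma,\ \sqrt2\,e^{-i\theta}\sinh\sigma):\sigma,\theta\in\R\bigr\}
 \subset\mathbb C^2.
\end{equation}
\end{corollary}

The second alternative gives a result with no spectral hypothesis. Let $\mathcal S_d$ be the set
of spacetime points at which some tangent flow is, up to rotation, a multiplicity-one product of
$\R^d$ with a shrinker as above. The shrinker may depend on the point.

\begin{corollary}[Arbitrary factors]\label{cor:gaps}
The tangent flow is unique at $\mathcal H^d$-almost every point of each countably
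$d$-rectifiable subset of $\mathcal S_d$ contained in a time slice. It is also unique at
$z\in\mathcal S_1$ if $z$ belongs to a connected set, not reduced to a point, on which the
Gaussian density is at least its value at $z$.
\end{corollary}

We do not know whether every asymptotically conical shrinker in $\R^3$ has definite radial form.
Uniqueness therefore remains open at points where both (i) and (ii) fail.

Our last result concerns the corresponding products in Ricci flow. Colding--Minicozzi~\cite{CM25}
proved that round cylinders are rigid among Ricci shrinkers, and Fang--Li~\cite{FL} extended this
to all rigid compact Einstein factors. We obtain rigidity for a noncompact factor. Let
$\Sigma_{\rm FIK}$ be the four-dimensional shrinker of Feldman--Ilmanen--Knopf~\cite{FIK03}.

\begin{theorem}[Rigidity of FIK cylinders]\label{thm:FIK}
Let $(M_i,g_i,f_i)$ be complete gradient Ricci shrinkers, based at minimum points of their
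potentials, which converge to $\Sigma_{\rm FIK}\times\R^d$ in the pointed smooth sense. Then
$M_i$ is isometric to $\Sigma_{\rm FIK}\times\R^d$ for all large $i$.
\end{theorem}

Two kinds of Jacobi fields must be controlled on $\Gamma$. Those which are constant along the
axis come from $E_0$. They grow linearly and move the asymptotic cone, and they need not be
integrable. The others are Hermite polynomials in $x$ with coefficients in the spaces $E_{j/2}$.
They are unbounded at bounded distance from the axis, so Simon's analytic reduction does not
apply to them. For $d\ge1$ they are always present, since $(|x|^2-2d)\vec H$ is one of them.

We separate the two kinds as Li~\cite{Li} does for Ricci flows modeled on the product of a
compact Einstein manifold and a Euclidean space. The first kind is absorbed into an analytic
finite-dimensional family of approximate shrinkers. The second kind is controlled all at once by
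a quadratic obstruction in the radial direction, a method introduced by Fang--Li~\cite{FL}. An
extension step and an improvement step are carried out on a fixed time block, and summation of
the dissipation confines the flow near the model. The alternation of extension and improvement
originates with Colding--Ilmanen--Minicozzi~\cite{CIM15}.

In the present setting the radial obstruction is an exact identity for varifolds
(Lemma~\ref{lem:radial}), similar to the Pohozaev identity of Giga--Kohn~\cite{GK85}. It requires
no expansion of the equation along the conical ends. Our variational family moves the asymptotic
cone, and it is built in scale-invariant spaces analogous to those of~\cite{CS21}. For the
extension step we apply the monotonicity formula to a truncated distance function. Such
non-concentration estimates were used by Lotay--Schulze--Sz\'ekelyhidi~\cite{LSS},
Sun--Wang--Xue~\cite{SWX} and Ghosh~\cite{Gho}. Here the distance is taken to a member of the
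variational family. This controls the conical and the Euclidean directions together, with no
iteration of radii. Definition~\ref{def:gaps} is modeled on Simon's hypotheses for cylindrical
tangent cones~\cite{Sim93}.

Section~\ref{sec:stationary} constructs the variational family and proves the radial identity
and a stationary inequality. Sections~\ref{sec:propagation} and~\ref{sec:improvement} contain
the extension and improvement steps. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:convergence}, together with versions for ancient flows and for shrinkers.
Section~\ref{sec:applications} derives the two corollaries, and Section~\ref{sec:ricci} proves
Theorem~\ref{thm:FIK}.

\section{A stationary inequality for cylinders over conical shrinkers}\label{sec:stationary}

\subsection{Reference spaces and first variation}

All measures below satisfy~\eqref{eq:area}. Unless stated otherwise, constants depend only on
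$\Sigma$, $d$ and $\Lambda$. We write $\langle y\rangle:=1+|y|$ and
$[u]_j:=\sum_{i\le j}|\nabla^iu|$. The spaces $L^2$ and $H^1$ carry the Gaussian weight, and
their $L^2$ pairing is denoted by $(\cdot,\cdot)$. Fields on $\Sigma$ are extended to $\Gamma$
independently of $x$.

The conical asymptotics give $|\nabla^jA|\le C_j\langle y\rangle^{-1-j}$ and a tubular
neighborhood of $\Sigma$ of radius $c\langle y\rangle$. If $\Sigma$ were invariant along a line,
this decay would force $A=0$. Hence
\begin{equation}\label{eq:injective}
 \R^k\longrightarrow\mathcal T,\qquad a\longmapsto a^\perp,\qquad\text{is injective.}
\end{equation}

The drift Laplacian $\mathcal L:=\Delta-\frac12\nabla_{y^T}$ satisfies
$\mathcal L|y|^2=2m-|y|^2$ on $\Sigma$. Integration against $|v|^2$ gives Ecker's
inequality~\cite{Eck00}
\begin{equation}\label{eq:ecker}
 \bigl\||y|v\bigr\|_{L^2}^2\le4m\|v\|_{L^2}^2+16\|\nabla v\|_{L^2}^2.
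\end{equation}
Thus $H^1$ embeds compactly in $L^2$. Since $\Sigma$ is complete and $A$ is bounded, $L_\Sigma$
is essentially self-adjoint and its spectrum is discrete and bounded above. On $\Gamma$ we have
$L_\Gamma=L_\Sigma+\Delta_x-\frac12x\cdot\nabla_x$. Let $\mathcal P_j$ be the space of Hermite
polynomials of degree $j$ on $\R^d$. Separation of variables gives
\begin{equation}\label{eq:kernel}
 K:=\ker L_\Gamma=\bigoplus_{j\ge0}\mathcal P_j\otimes E_{j/2}.
\end{equation}
Let $\mathfrak m\subset\mathfrak{so}(N)$ consist of the skew maps that interchange $\R^k$ and
$\R^d$. The fields $(BX)^\perp$, $B\in\mathfrak m$, form the space
$\mathcal P_1\otimes\mathcal T$. We put
\[
 K_{\rm split}:=E_0\oplus(\mathcal P_1\otimes\mathcal T).
\]

Call an integral $n$-varifold $\mu$ \emph{admissible} if its first variation is given by a mean
curvature vector $\vec H$ and
\[
 \phi:=\vec H+\tfrac12X^\perp\qquad\text{satisfies}\qquad
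 \|\phi\|^2:=\int|\phi|^2\rho\dd\mu<\infty.
\]
The vector $\vec H$ is normal almost everywhere~\cite{Bra78}. For $C^1$ vector fields $V$ of
polynomial growth, the first variation of $F$ is therefore
\begin{equation}\label{eq:first-variation}
 \int\bigl(\Div_TV-\tfrac12X\cdot V\bigr)\rho\dd\mu=-\int V\cdot\phi\,\rho\dd\mu.
\end{equation}

For a normal field $U$ on $\Gamma$, let $\mathcal F(U)$ be the Gaussian area of its graph. Its
Hessian at $0$ is $-L_\Gamma$. We use $\mathcal F$ only when $|A||U|+|\nabla U|$ is small and
\begin{equation}\label{eq:position}
 0.99|X|-1\le|X+U|\le1.01|X|+1.
\end{equation}
In this range the integrand of $\mathcal F$, and its derivatives in $(U,\nabla U)$ of order at
most three, are bounded by $Ce^{-|X|^2/5}$. Consequently, with
$\|V\|_*:=\sup_\Gamma e^{-|X|^2/100}[V]_1$,
\begin{equation}\label{eq:multilinear}
 |\D^l\mathcal F(U)[V_1,\dots,V_l]|\le C\|V_1\|_*\cdots\|V_l\|_*,\qquad1\le l\le3.
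\end{equation}

\subsection{The conical variational family}

Fix $\chi\in C_c^\infty(\Sigma)$ with $\chi\ge0$ and $(\chi\psi,\psi)>0$ for every nonzero
$\psi\in E_0$. For a normal field $V$ on $\Gamma$, let $\pi V$ be the orthogonal projection of
$\chi V$ to $E_0$. Then $\pi$ restricts to an automorphism of $E_0$.

\begin{lemma}[Variational family]\label{lem:family}
There is an analytic family of normal fields $v_b$ on $\Sigma$, defined for $b$ near zero in
$E_0$, with $v_0=0$ and $\pi v_b=b$. Writing $\Gamma_b$ for the graph of $v_b$ over $\Gamma$ and
$e(b):=F(\Gamma_b)$, it has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\nabla^j\D_b^lv_b|\le C\langle y\rangle^{1-j}$ for $j\le6$ and $l\le2$.
\item The function $e$ is analytic, $\nabla e(0)=0$ and $\nabla^2e(0)=0$. The differential
$\D v_0$ maps $E_0$ onto $E_0$.
\item The defect $\phi_b$ of $\Gamma_b$ satisfies $\|\phi_b\|_{C^1}\le C|\nabla e(b)|$, and
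\begin{equation}\label{eq:family-gradient}
 \D\mathcal F(v_b)[V]=(\nabla e(b),\pi V)\qquad\text{whenever }\|V\|_*<\infty.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Adjoin the punctured asymptotic cone at $t=0$ to the spacetime track of $\sqrt{-t}\,\Sigma$.
Near the cone the track is a graph whose spatial derivatives are bounded, and the flow equation
bounds its time derivatives. The result is thus a smooth manifold with boundary. For a normal
field $v$ on $\Sigma$, define
\[
 v^{(\ell)}(\sqrt{-t}\,y,t):=(-t)^{\ell/2}v(y).
\]
Let $\mathcal X$ be the Banach space of fields for which $v^{(1)}$ has finite parabolic
$C^{6,1/2}$ norm on the compact region $\{1\le|y|^2-t\le4\}$ of the track. Define $\mathcal Y$ in
the same way, using $v^{(-1)}$ and $C^{4,1/2}$. By scaling,
$|\nabla^jv|\le C\|v\|_{\mathcal X}\langle y\rangle^{1-j}$ for $j\le6$, and
$|g|\le C\|g\|_{\mathcal Y}\langle y\rangle^{-1}$. The equation $L_\Sigma v=g$ is equivalent to
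\begin{equation}\label{eq:parabolic}
 (\Delta^\perp-\nabla_t^\perp)v^{(1)}+\langle A_{ij},v^{(1)}\rangle A_{ij}=g^{(-1)},
\end{equation}
where $\nabla_t^\perp$ is taken along normal trajectories.

We claim that an $H^1$ solution with $g\in\mathcal Y$ belongs to $\mathcal X$. Put $r=|y|$.
Since $\mathcal Lr^\alpha=-\frac\alpha2r^\alpha+O(r^{\alpha-2})$,
\[
 \bigl(\mathcal L+\tfrac12+|A|^2\bigr)(r-r^{1/2})=-\tfrac14r^{1/2}+O(r^{-1}).
\]
Kato's inequality gives $(\mathcal L+\frac12+|A|^2)|v|\ge-|g|$ weakly. Choose $R_0$ large and
then $M$ large. The function $\zeta:=(|v|-M(r-r^{1/2}))_+$ on $\{r\ge R_0\}$ vanishes near
$r=R_0$ and satisfies $(\mathcal L+1)\zeta\ge0$. Hence $\|\nabla\zeta\|_{L^2}\le\|\zeta\|_{L^2}$.
By~\eqref{eq:ecker}, $\zeta=0$ if $R_0^2>4m+16$. Thus $|v|\le C\langle y\rangle$, which says that
$v^{(1)}$ is locally bounded up to $t=0$. Interior Schauder estimates for~\eqref{eq:parabolic} on
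backward cylinders prove the claim.

It follows that $L_\Sigma:\mathcal X\to\mathcal Y$ has kernel $E_0$ and range
$\mathcal Y\cap E_0^\perp$. Therefore
\begin{equation}\label{eq:augmented}
 (v,\lambda)\longmapsto(L_\Sigma v+\chi\lambda,\ \pi v)
\end{equation}
is an isomorphism from $\mathcal X\times E_0$ to $\mathcal Y\times E_0$.

Let $\mathcal N(v)$ be the projection to the normal bundle of $\Sigma$ of the defect of the graph
of $v$. Then $\mathcal N(v)^{(-1)}$ is the projection of the mean curvature minus the normal
velocity of the graphs of $v^{(1)}$. This is a rational function of $v^{(1)}$, its first two
spatial derivatives and its time derivative, with smooth coefficients on the track. So
$\mathcal N:\mathcal X\to\mathcal Y$ is analytic near zero, and $\D\mathcal N(0)=L_\Sigma$.
Let $\omega(v)$ be the ratio of the Gaussian area elements of the graph and of $\Sigma$. The
analytic implicit function theorem and~\eqref{eq:augmented} solve
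\[
 \mathcal N(v_b)+\omega(v_b)^{-1}\chi\lambda(b)=0,\qquad\pi v_b=b.
\]
Here $\omega$ is needed only on the compact support of $\chi$. This proves (i), and
$\|\phi_b\|_{C^1}\le C|\lambda(b)|$.

By the first variation formula,
$\D\mathcal F(v_b)[V]=-(\omega\mathcal N(v_b),V)=(\lambda(b),\pi V)$. Taking $V=\D v_b[a]$, for
which $\pi V=a$, gives $\lambda=\nabla e$. This proves (iii) and the analyticity of $e$. Finally,
$L_\Sigma\D v_0[a]+\chi\D\lambda(0)[a]=0$. Pairing with $\D\lambda(0)[a]\in E_0$ gives
$\D\lambda(0)=0$. Hence $\D v_0$ takes values in $E_0$ and inverts $\pi|_{E_0}$.
\end{proof}

The \L{}ojasiewicz gradient inequality~\cite{Loj65} provides $p_\Sigma\in(1,2]$ with
$|e(b)-\Theta|\le C|\nabla e(b)|^{p_\Sigma}$ near zero. We set
\begin{equation}\label{eq:exponent}
 p:=\min\{3/2,p_\Sigma\}.
\end{equation}
Fix $b_0>0$ so small that all these statements hold for $|b|\le2b_0$, with
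$|v_b|\le\langle y\rangle/100$. By (i) we may also assume that the $\Gamma_b$ have uniformly
bounded curvature and tubular neighborhoods of a uniform radius. By (iii), $|X^\perp|\le C$ on
$\Gamma_b$.

\subsection{The radial obstruction}

\begin{lemma}[Radial identity]\label{lem:radial}
For every admissible $\mu$ and every unit vector $a\in\R^N$,
\begin{equation}\label{eq:radial}
 \left|\int(|X|^2-2n)\,|a^\perp|^2\rho\dd\mu\right|\le C\|\phi\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $q:=|X|^2-2n$, $\ell:=X\cdot a$, $V_1:=q\ell a$ and $V_2:=(\ell^2-2)X$. Then
\[
 \begin{split}
 \Div_TV_1-\tfrac12X\cdot V_1&=q|a^T|^2+2\ell X^T\cdot a-\tfrac12q\ell^2,\\
 \Div_TV_2-\tfrac12X\cdot V_2&=2\ell X^T\cdot a-\tfrac12q(\ell^2-2).
 \end{split}
\]
The difference is $-q|a^\perp|^2$. By~\eqref{eq:first-variation}, the integral
in~\eqref{eq:radial} equals $\int(V_1-V_2)\cdot\phi\,\rho\dd\mu$. Now apply Cauchy--Schwarz
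and~\eqref{eq:area}.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Suppose that $\Sigma$ has definite radial form. If $u\in K$ and
\begin{equation}\label{eq:obstruction}
 \sum_{l=1}^d\int_\Gamma(|X|^2-2n)\,|\partial_{x_l}u|^2\rho=0,
\end{equation}
then $u\in K_{\rm split}$.
\end{lemma}

\begin{proof}
Write $u=\sum P_{j,\alpha}\psi_{j,\alpha}$, where $(P_{j,\alpha})_\alpha$ is an orthonormal basis
of $\mathcal P_j$ and $\psi_{j,\alpha}\in E_{j/2}$. Split the weight into $|y|^2-2m$ and
$|x|^2-2d$. Terms with different $j$ do not interact. For the first weight this follows from the
orthogonality of the Hermite spaces, and for the second from that of the spaces $E_{j/2}$.

Let $\gamma_d$ be the Gaussian probability measure on $\R^d$ with density proportional to
$e^{-|x|^2/4}$. For $P,P'\in\mathcal P_{j-1}$, integration by parts gives
\begin{equation}\label{eq:hermite}
 \int(|x|^2-2d)PP'\dd\gamma_d=2\int x\cdot\nabla(PP')\dd\gamma_d=4(j-1)\int PP'\dd\gamma_d.
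\end{equation}
Moreover, $\int\nabla P_{j,\alpha}\cdot\nabla P_{j,\alpha'}\dd\gamma_d=\frac j2\delta_{\alpha\alpha'}$.
The left side of~\eqref{eq:obstruction} is therefore
\[
 (4\pi)^{-m/2}\sum_{j\ge1}\sum_\alpha\frac j2\,Q_j(\psi_{j,\alpha}).
\]
All terms have the same sign, so $\psi_{j,\alpha}\in\mathcal T$ for every $j\ge1$. For $j\ge2$
this means $\psi_{j,\alpha}=0$.
\end{proof}

Under alternative (ii), the next lemma takes the place of the radial identity. It is a
quantitative form of a computation of Colding--Minicozzi~\cite[Section~7]{CM12}. Write
\[
 F_{Z,T}(\mu):=(4\pi T)^{-n/2}\int e^{-|X-Z|^2/(4T)}\dd\mu.
\]

\begin{lemma}[Change of center]\label{lem:center}
If $\mu$ is admissible, $|Z|\le1/2$ and $|a|\le1/4$, then for every $R$ there is $c_R>0$ such that
\[
 c_R\int_{B_R}\bigl(|Z^\perp|^2+a^2|X^\perp|^2\bigr)\dd\mu\le F(\mu)-F_{Z,1+a}(\mu)+C\|\phi\|.
\]
\end{lemma}

\begin{proof}
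For $0\le\tau\le1$ put $T=1+a\tau^2$, $W=X-\tau Z$ and $Y=Z+a\tau X$. Let $\rho_\tau$ be the
kernel of $F_{\tau Z,T}$. Since $Y=a\tau W+TZ$,
\[
 \partial_\tau\rho_\tau=\Bigl(\frac{W\cdot Y}{2T^2}-\frac{na\tau}T\Bigr)\rho_\tau
 =\frac{W^\perp\cdot Y}{2T^2}\rho_\tau-\Div_T\Bigl(\frac{\rho_\tau Y}T\Bigr).
\]
Integrate, and use $\vec H=\phi-\frac12X^\perp$ and $W-TX=-\tau Y$. This gives
\[
 \frac{\mathrm d}{\mathrm d\tau}F_{\tau Z,T}(\mu)
 =\int\Bigl(\frac{\phi\cdot Y}T-\frac{\tau|Y^\perp|^2}{2T^2}\Bigr)\rho_\tau\dd\mu.
\]
As $T\le5/4$, the integral of $|Y|^2\rho_\tau^2/\rho$ is bounded, so the first term contributes
at most $C\|\phi\|$. To finish, integrate in $\tau$ and use
$\int_0^1\tau|Z^\perp+a\tau X^\perp|^2\dd\tau\ge c(|Z^\perp|^2+a^2|X^\perp|^2)$.
\end{proof}

\subsection{Comparison of Gaussian areas}

For $0<\kappa<1$ put $R(\kappa):=\sqrt{7\log(1/\kappa)}$. We say that $\mu$ is
\emph{graphical to radius $R$} with graph function $U$ if $U$ is a $C^2$ normal field on
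$\Gamma\cap B_R$, its graph is a relatively open subset of $\spt\mu$ on which $\mu$ has
multiplicity one, and this graph contains $\spt\mu\cap B_{0.98R}$. By~\eqref{eq:area}, for
$R=R(\kappa)$,
\begin{equation}\label{eq:tail}
 \int_{|X|\ge0.98R-2}(1+|X|^2)\rho\dd\mu\le Ce^{-0.23R^2}\le C\kappa^{3/2}.
\end{equation}

\begin{theorem}[Stationary inequality]\label{thm:stationary}
For every $A_0$ there are $\kappa_0,C>0$ with the following property. Let $0<\kappa\le\kappa_0$
and $|b|\le b_0$. Suppose that $\mu$ is admissible and graphical to radius $R(\kappa)$ with graph
function $v_b+u$, and that
\[
 [u]_2\le A_0\kappa^{1/2}e^{|X|^2/100},\qquad\|\phi\|\le\kappa.
\]
Then $|F(\mu)-\Theta|\le C\kappa^p$.
\end{theorem}

\begin{proof}
Let $R=R(\kappa)$. Multiply $u$ by a cutoff which equals one on $B_{R-1}$ and is supported in
$B_R$, and call the result $\tilde u$. Put $U:=v_b+\tilde u$ and $c:=\pi\tilde u$. Then
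$\|\tilde u\|_*+|c|\le C\kappa^{1/2}$ and $[\tilde u]_2\le C\kappa^{0.43}$. In particular,
\eqref{eq:multilinear} holds on the segment from $v_b$ to $U$. Applying~\eqref{eq:tail} to $\mu$
and to the graph of $U$ gives
\begin{equation}\label{eq:localization}
 |F(\mu)-\mathcal F(U)|\le C\kappa^{3/2}.
\end{equation}

Let $\|V\|_*\le1$. Split $V$ by a cutoff into a field supported in $B_{R-1}$ and a field that
vanishes on $B_{R-2}$. By~\eqref{eq:first-variation}, the first contributes at most $C\|\phi\|$
to $\D\mathcal F(U)[V]$. The second contributes at most
$C\int_{\Gamma\setminus B_{R-2}}e^{-0.19|X|^2}\le C\kappa$. Thus
\begin{equation}\label{eq:almost-critical}
 |\D\mathcal F(U)[V]|\le C\kappa\|V\|_*.
\end{equation}

For a unit vector $a\in E_0$ put $\dot v:=\D v_b[a]$, so that $\|\dot v\|_*\le C$ and
$\pi\dot v=a$. Differentiating~\eqref{eq:family-gradient} in $b$ gives
$\D^2\mathcal F(v_b)[\tilde u,\dot v]=\nabla^2e(b)[a,c]$. By Taylor's formula,
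\[
 \D\mathcal F(U)[\dot v]=(\nabla e(b),a)+\nabla^2e(b)[a,c]+O(\kappa)
 =(\nabla e(b+c),a)+O(\kappa).
\]
Hence $|\nabla e(b+c)|\le C\kappa$ by~\eqref{eq:almost-critical}. The trapezoid rule
and~\eqref{eq:family-gradient} give
\[
 \begin{split}
 \mathcal F(U)-e(b)&=\tfrac12(\nabla e(b),c)+\tfrac12\D\mathcal F(U)[\tilde u]+O(\kappa^{3/2}),\\
 e(b+c)-e(b)&=\tfrac12(\nabla e(b),c)+\tfrac12(\nabla e(b+c),c)+O(\kappa^{3/2}).
 \end{split}
\]
In each line the second term on the right is $O(\kappa^{3/2})$. Therefore
$|\mathcal F(U)-e(b+c)|\le C\kappa^{3/2}$. Together with~\eqref{eq:localization} and
$|e(b+c)-\Theta|\le C\kappa^{p_\Sigma}$, this proves the theorem.
\end{proof}

\section{Propagation along the flow}\label{sec:propagation}

\subsection{One time block}

A \emph{block} is a rescaled integral Brakke flow $(\mu_s)_{0\le s\le9}$. Its dissipation is
$\delta:=(F(\mu_0)-F(\mu_9))^{1/2}$. For nonnegative $f$ with bounded $C^1$ norm, Brakke's
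inequality reads
\[
 \int f\rho\dd\mu_{s'}-\int f\rho\dd\mu_s
 \le\int_s^{s'}\!\!\int\bigl(\nabla f\cdot\phi-f|\phi|^2\bigr)\rho\dd\mu_\sigma\dd\sigma,
 \qquad s\le s'.
\]
Taking $f=1$ gives $\int_0^9\|\phi\|^2\le\delta^2$. So there is a \emph{good time}
$s_*\in[6,8]$, at which $\mu_{s_*}$ is admissible and $\|\phi\|\le\delta$. For $f$ of either
sign, apply the inequality to $\sup|f|\pm f$ to obtain
\begin{equation}\label{eq:motion}
 \left|\int f\rho\dd\mu_{s'}-\int f\rho\dd\mu_s\right|
 \le\delta^2\sup|f|+\delta\left(\int_0^9\!\!\int|\nabla f|^2\rho\dd\mu_\sigma\dd\sigma\right)^{1/2}.
\end{equation}
Weak convergence of measures satisfying~\eqref{eq:area} is metrized by
\[
 \bd(\mu,\mu'):=\sup\left\{\int f\rho\dd(\mu-\mu'):|f|\le1,\ |\nabla f|\le1\right\}.
\]
By~\eqref{eq:motion}, $\bd(\mu_s,\mu_{s'})\le C\delta$ throughout a block.

\subsection{Distance to the variational family}

Fix a small $r_0>0$. Let $g$ be a smooth nondecreasing function with $g(\tau)=\tau$ for
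$\tau\le r_0^2$, with $g(\tau)\le\tau$ everywhere, and with $g$ constant for $\tau\ge4r_0^2$. Set
\[
 w_b:=g\bigl(\dist(\cdot,\Gamma_b)^2\bigr),\qquad
 \sD_b(\mu)^2:=\int w_b\,\rho\dd\mu+|\nabla e(b)|^2.
\]
The functions $w_b$, $|b|\le b_0$, are uniformly bounded in $C^2(\R^N)$.

\begin{lemma}[Pointwise distance estimate]\label{lem:distance}
For every block, every $|b|\le b_0$ and every $s\in[5,9]$,
\[
 w_b(X)\le C\,\sD_b(\mu_0)^2e^{|X|^2/100}\qquad\text{on }\spt\mu_s.
\]
\end{lemma}

\begin{proof}
Write $w=w_b$. For an $n$-plane $P$, identified with its orthogonal projection, put
$\mathcal L_P:=\tr_P\nabla^2-\frac12X\cdot\nabla$. Let $X=Y+z$, where $Y\in\Gamma_b$, $z$ is
normal at $Y$ and $|z|\le2r_0$. Let $\Pi$ be the normal projection at $Y$, and put
$\eta:=\tr_P\Pi$ and $A^z:=\langle A,z\rangle$. The squared distance has gradient $2z$ and Hessian
$2\Pi-2A^z+O(|z|^2)$. The restriction of $\mathrm{Id}-P$ to $T_Y\Gamma_b$ is nonnegative with
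trace $\eta$, so $\tr_PA^z=\vec H\cdot z+O(|z|\eta)$. Consequently
\[
 \mathcal L_P\dist(\cdot,\Gamma_b)^2=2\eta-2\phi_b\cdot z+O(|z|\eta+|z|^2).
\]
If $r_0$ is small and $|z|\le r_0$, this gives
\[
 \mathcal L_Pw\ge\eta-C(w+|\nabla e(b)|^2),\qquad|P\nabla w|^2\le4\eta w.
\]
Elsewhere $w\ge r_0^2$, while $\mathcal L_Pw$ and $\nabla w$ are bounded. Fix any
$\lambda>|\nabla e(b)|^2$ and put $W:=w+\lambda$. On all of $\R^N$ and for every $P$,
\[
 \mathcal L_PW^{3/4}=\tfrac34W^{-1/4}\Bigl(\mathcal L_Pw-\frac{|P\nabla w|^2}{4W}\Bigr)
 \ge-C_1W^{3/4}.
\]

In the variables of the unrescaled flow, $f(X,t):=(-t)^{C_1}W^{3/4}(X/\sqrt{-t})$ therefore
satisfies $\partial_tf-\tr_P\nabla^2f\le0$. By the weighted monotonicity formula, the integral of
$f$ against a backward heat kernel is nonincreasing. An integral Brakke flow has Gaussian density
at least one on its support. For $X\in\spt\mu_s$ and $X_0:=e^{-s/2}X$ we obtain
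\[
 W^{3/4}(X)\le C\int W^{3/4}(Z)\,e^{-|Z-X_0|^2/4}\dd\mu_0(Z).
\]
Apply H\"older's inequality with exponents $4/3$ and $4$. Since
\[
 -|Z-X_0|^2+\tfrac34|Z|^2=3|X_0|^2-\tfrac14|Z-4X_0|^2,
\]
the area bound gives $W(X)\le Ce^{|X_0|^2}\int W\rho\dd\mu_0$. Now $e^{-s}\le e^{-5}<1/100$, and
we let $\lambda\downarrow|\nabla e(b)|^2$.
\end{proof}

\subsection{Extension of the graphical region}

Fix a radial function $\xi\ge0$ in $C_c^\infty(B_1)$ whose integral over an $n$-plane through the
origin is one. We use two standard results, for objects satisfying~\eqref{eq:area}.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Suppose that an integral varifold in $B_{10}$ has $\int|\vec H|^2$ sufficiently small, and
that its support is sufficiently close to a plane through the origin. Then $\int\xi$ is as close
as we wish to an integer. This follows from Allard's compactness and constancy
theorems~\cite{All72}.
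\item Suppose that an integral Brakke flow in $B_{10}\times[-10,10]$ has support sufficiently
close to a plane through the origin, and that $\int\xi$ is sufficiently close to one at all
times. Then in $B_2\times[-4,4]$ the flow is a smooth multiplicity-one graph, whose $C^4$ norm is
as small as we wish. This is Brakke's regularity theorem~\cite{Bra78,KT14,Ton14}.
\end{enumerate}

\begin{proposition}[Extension]\label{prop:extension}
There are $\epsilon,A_0>0$ with the following property. Suppose that a block, a parameter $b$ and
a number $\kappa>0$ satisfy
\[
 \bd(\mu_0,\Gamma)+|b|\le\epsilon,\qquad\delta+\sD_b(\mu_0)^2\le\kappa\le\epsilon.
\]
Then, for $6\le s\le8$, $\mu_s$ is graphical to radius $R(\kappa)$ with graph function $v_b+u_s$,
and
\begin{equation}\label{eq:graph-bound}
 [u_s]_2\le A_0\,\sD_b(\mu_0)\,e^{|X|^2/100}.
\end{equation}
Moreover, $|F(\mu_s)-\Theta|\le C\kappa^p$ for $0\le s\le9$.
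\end{proposition}

\begin{proof}
Put $R':=\sqrt{7.5\log(1/\kappa)}$. For $Z\in\Gamma_b\cap B_{R'}$ define
\[
 r=r(Z):=\frac{r_1}{1+|Z|},\qquad
 \vartheta(Z,s):=r^{-n}\int\xi\Bigl(\frac{X-Z}r\Bigr)\dd\mu_s.
\]
We first choose $r_1$ small and then $\epsilon$ small. The symbol $o(1)$ denotes quantities that
tend to zero with $\epsilon$, uniformly in $Z$, once $r_1$ is fixed.

By Lemma~\ref{lem:distance}, for $s\in[5,9]$ the set $\spt\mu_s\cap B_{R'+1}$ lies within
$\kappa^{2/5}$ of $\Gamma_b$. In $B_{20r}(Z)$ it therefore lies within $(Cr_1+o(1))r$ of the
tangent plane of $\Gamma_b$ at $Z$. On this ball $\rho$ is comparable to $\rho(Z)$, and
\begin{equation}\label{eq:small-defect}
 \delta e^{|Z|^2/8}\le\kappa^{1/16}.
\end{equation}
The right side absorbs every fixed power of $r^{-1}$. Since $|\vec H|\le|\phi|+|X|/2$, at a good
time we have
\[
 r^{2-n}\int_{B_{10r}(Z)}|\vec H|^2\dd\mu_{s_*}\le Cr_1^2+o(1).
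\]
By (A), $\vartheta(Z,s_*)$ is close to an integer. By continuity in $Z$, this integer is constant
on each component of $\Gamma_b\cap B_{R'}$. Each component contains a minimum point of $|X|$, at
which $|X|=|X^\perp|\le C$. There the integer is one, because $b$ and $\bd(\mu_{s_*},\Gamma)$ are
$o(1)$. Next apply~\eqref{eq:motion} to $f=r^{-n}\xi((X-Z)/r)/\rho$. By~\eqref{eq:small-defect},
$\vartheta(Z,s)-\vartheta(Z,s_*)=o(1)$ for all $s$. Thus $\vartheta$ is uniformly close to one.

During a time $O(r^2)$, the rescaling displaces points near $Z$ by $O(r_1r)$. So (B) applies at
scale $r$ to the unrescaled flow, near every $(Z,s)$ with $5.5\le s\le8.5$. For small $\kappa$ we
have $1.01R(\kappa)+5\le R'$. By~\eqref{eq:position}, the local graphs combine to a single graph
$v_b+u_s$ over $\Gamma\cap B_{R(\kappa)+1}$. Its part over $B_{R(\kappa)}$ contains
$\spt\mu_s\cap B_{0.98R(\kappa)}$, and $|u_s|$ is comparable to the distance from $\Gamma_b$.

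The field $v_b+u_s$ solves the quasilinear parabolic system for rescaled graphical flows. By
Lemma~\ref{lem:family}(iii), $v_b$ solves it up to an error bounded in $C^1$ by $C|\nabla e(b)|$.
Hence $u_s$ solves a linear parabolic system with this error as its source. At scale $r$ the
coefficients have uniform H\"older bounds, since $r|Z|\le r_1$. Interior Schauder estimates and
Lemma~\ref{lem:distance} give
\[
 [u_s]_2\le C(1+|X|)^2\,\sD_b(\mu_0)\,e^{(1.01|X|+2)^2/200},
\]
which implies~\eqref{eq:graph-bound}. The last assertion follows from
Theorem~\ref{thm:stationary} at time $s_*$, because $F$ varies by $\delta^2$ on the block.
\end{proof}

\section{Improvement toward the conical family}\label{sec:improvement}

We now optimize the parameter and the axis. For $B\in\mathfrak m$, let $e^{-B}\mu$ denote the
rotated measure. Decreasing $b_0$ if necessary, assume that $e^B\R^d\ne\R^d$ for $0<|B|\le b_0$.
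Define
\[
 \sD(\mu):=\min\bigl\{\sD_b(e^{-B}\mu):|b|\le b_0,\ B\in\mathfrak m,\ |B|\le b_0\bigr\}.
\]

If $\bd(\mu,\Gamma)\to0$, then $\sD(\mu)\to0$ and the minimizers $(B,b)$ tend to zero. Indeed, a
limit of minimizers satisfies $\Gamma\subset e^B\Gamma_b$. Then $\Gamma$ is a union of components
of $e^B\Gamma_b$, so it is invariant along $e^B\R^d$. By~\eqref{eq:injective}, $B=0$. It follows
that $v_b=0$ and $b=\pi v_b=0$.

Say that $\mu$ has property $(G_\beta)$ if there are $d$ vectors $(Z_l,a_l)\in\R^N\times\R$ which
span a $d$-volume at least $\beta$ and satisfy
\[
 |Z_l|\le\tfrac12,\qquad|a_l|\le\tfrac14,\qquad F_{Z_l,1+a_l}(\mu)\ge\Theta.
\]
This property is invariant under rotations, and it is vacuous when $d=0$.

\begin{theorem}[Improvement]\label{thm:improvement}
Let $\beta>0$. There are $\epsilon,C>0$, depending also on $\beta$, with the following property.
Consider a block with $\bd(\mu_0,\Gamma)+\delta\le\epsilon$. Suppose that $\Sigma$ has definite
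radial form, or that $\mu_s$ has property $(G_\beta)$ for all $s\in[6,8]$. Then
\begin{equation}\label{eq:improvement}
 \sD(\mu_0)^2\le C\delta,\qquad|F(\mu_s)-\Theta|\le C\delta^p\quad(0\le s\le9).
\end{equation}
\end{theorem}

\begin{proof}
The second inequality follows from the first by Proposition~\ref{prop:extension}, applied to the
optimally rotated block with any $\kappa>(C+1)\delta$.

Suppose that the first inequality fails. Then there are blocks $\mu^i$, all satisfying the same
alternative, with
\[
 \bd(\mu_0^i,\Gamma)\to0,\qquad\sD_i:=\sD(\mu_0^i)>0,\qquad\delta_i=o(\sD_i^2).
\]
Let $(B_i,b_i)\to0$ be minimizers. Let $\nu_i$ be the slice of $e^{-B_i}\mu^i$ at a good time.
Proposition~\ref{prop:extension} with $\kappa_i=2\sD_i^2$ shows that $\nu_i$ is graphical to
radius $R(\kappa_i)\to\infty$, with graph function $v_{b_i}+u_i$. It also gives
\begin{equation}\label{eq:energy-small}
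 |F(\nu_i)-\Theta|\le C\sD_i^{2p}=o(\sD_i^2).
\end{equation}
By~\eqref{eq:graph-bound}, along a subsequence,
\[
 u_i/\sD_i\to u\quad\text{in }C^1_{\rm loc},\qquad\|u\|_*\le A_0,\qquad
 \nabla e(b_i)/\sD_i\to\lambda\in E_0.
\]

\emph{Step 1: $u\in K$ and $\lambda=0$.}
For a compactly supported normal field $V$, the first variation of the graph of $v_{b_i}+u_i$ in
the direction $V$ is $O(\delta_i)$. Subtract~\eqref{eq:family-gradient}, divide by $\sD_i$ and
pass to the limit. This gives $L_\Gamma u=\chi\lambda$ weakly. Both $u$ and $\lambda$ belong to
$H^1$, and $L_\Gamma\lambda=0$. Pairing with $\lambda$ yields $(\chi\lambda,\lambda)=0$, which
proves the claim.

\emph{Step 2: $u\in K_{\rm split}$.}
For $a\in\R^d$, the vector $a+\partial_au_i$ is tangent to the graph, because $v_{b_i}$ is
independent of $x$. Thus on the graph
\begin{equation}\label{eq:tilt}
 a^\perp=-(\partial_au_i)^\perp,\qquad\text{and so}\qquad
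 a^\perp/\sD_i\to-\partial_au\quad\text{locally uniformly.}
\end{equation}

Assume first that the radial form is definite. Apply Lemma~\ref{lem:radial} to $\nu_i$ and divide
by $\sD_i^2$. The right side tends to zero. By~\eqref{eq:tail}, so does the contribution from
outside the graph. On the graph, \eqref{eq:graph-bound} justifies dominated convergence. Hence
$u$ satisfies~\eqref{eq:obstruction}, and Lemma~\ref{lem:obstruction} applies.

Assume instead property $(G_\beta)$. Let $(Z,a)$ be one of its $d$ vectors for $\nu_i$, and write
$Z=(y',x')$. By Lemma~\ref{lem:center} and~\eqref{eq:energy-small}, for every fixed $R$,
\[
 \int_{B_R}\bigl(|Z^\perp|^2+a^2|X^\perp|^2\bigr)\dd\nu_i=o(\sD_i^2).
\]
Since $\Sigma$ is smooth and is not a plane, it is not a cone. So $X^\perp\not\equiv0$ on
$\Gamma$, and therefore $a\to0$. By~\eqref{eq:tilt} and~\eqref{eq:injective}, $|y'|\le C\sD_i$.
Along a subsequence, $x'$ converges to some $\bar x$ and $y'/\sD_i$ converges to some $\bar y$,
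and then $\partial_{\bar x}u=\bar y^\perp\in\mathcal T$. The $d$ limits $\bar x$ form a basis of
$\R^d$, by the volume bound. Thus $u$ differs from an element of $\mathcal P_1\otimes\mathcal T$
by a field independent of $x$, and again $u\in K_{\rm split}$.

\emph{Step 3: a better model.}
By Lemma~\ref{lem:family}(ii) we can write $u=\D v_0[c]+(BX)^\perp$ with $c\in E_0$ and
$B\in\mathfrak m$. Put
\[
 b_i':=b_i+\sD_ic,\qquad B_i':=B_i+\sD_iB,\qquad\Gamma_i':=e^{-B_i}e^{B_i'}\Gamma_{b_i'}.
\]
We have $e^{-B_i}e^{B_i'}=\mathrm{Id}+\sD_iB+o(\sD_i)$. On compact sets, $\Gamma_i'$ is therefore
the graph of $v_{b_i}+\sD_iu+o(\sD_i)$. Hence $w_i':=g(\dist(\cdot,\Gamma_i')^2)$ is $o(\sD_i^2)$
on bounded subsets of $\spt\nu_i$. Every $Y\in\Gamma_{b_i}$ lies within $C\sD_i(1+|Y|)$ of
$\Gamma_i'$, so Lemma~\ref{lem:distance} gives $w_i'\le C\sD_i^2e^{|X|^2/100}$ on all of
$\spt\nu_i$. It follows that
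\[
 \int w_i'\,\rho\dd\nu_i=o(\sD_i^2).
\]
By~\eqref{eq:motion}, replacing $\nu_i$ with $e^{-B_i}\mu_0^i$ changes this integral by
$O(\delta_i)=o(\sD_i^2)$. Finally, $\lambda=0$ and $\nabla^2e(0)=0$ give
$|\nabla e(b_i')|=o(\sD_i)$. Thus $\sD_{b_i'}(e^{-B_i'}\mu_0^i)=o(\sD_i)$, which contradicts the
minimality of $\sD_i$.
\end{proof}

\section{Summation, confinement and convergence}\label{sec:convergence}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By monotonicity and the tangent flow hypothesis, $\mathcal E(s):=F(\mu_s)-\Theta$ decreases to
zero. Under alternative (ii), apply Definition~\ref{def:gaps} with $r=\frac12e^{-s/2}$ and use the
monotonicity formula at the points $(Z_l,t_l)$. This shows that $\mu_s$ has property
$(G_{4^{-d}\beta})$ for all large $s$. Under either alternative, let $\epsilon$ be the constant of
Theorem~\ref{thm:improvement}.

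Choose a late time $s_0$ from the given tangent sequence, and put
\[
 s_j:=s_0+9j,\qquad\mathcal E_j:=\mathcal E(s_j),\qquad
 \delta_j^2:=\mathcal E_j-\mathcal E_{j+1},\qquad\alpha:=1-1/p.
\]
We may assume $\delta_j\le\epsilon/2$ for all $j$. Whenever $\bd(\mu_{s_j},\Gamma)\le\epsilon/2$,
Theorem~\ref{thm:improvement} gives $\mathcal E_j\le C\delta_j^p$. If $\delta_j>0$, concavity then
yields
\begin{equation}\label{eq:sum}
 \mathcal E_j^\alpha-\mathcal E_{j+1}^\alpha
 \ge\alpha\mathcal E_j^{-1/p}\delta_j^2\ge c\delta_j.
\end{equation}
The outer inequality also holds when $\delta_j=0$. If $J$ were the first index with
$\bd(\mu_{s_J},\Gamma)>\epsilon/2$, we would have
\[
 \bd(\mu_{s_J},\Gamma)\le\bd(\mu_{s_0},\Gamma)+C\sum_{j<J}\delta_j
 \le\bd(\mu_{s_0},\Gamma)+C\mathcal E_0^\alpha.
\]
The right side is smaller than $\epsilon/2$ when $s_0$ is late enough. So there is no such $J$,
and~\eqref{eq:sum} holds for every $j$. Therefore $\sum\delta_j<\infty$ and $\mu_s$ is Cauchy for
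$\bd$. Its limit is $\Gamma$, because this is its limit along the tangent sequence.

For the rate, $\mathcal E_j-\mathcal E_{j+1}\ge c\mathcal E_j^{2/p}$ implies
$\mathcal E_{j+1}^{1-2/p}-\mathcal E_j^{1-2/p}\ge c$ as long as $\mathcal E_{j+1}>0$. Hence
\[
 \mathcal E_j\le Cj^{-p/(2-p)},\qquad\sum_{i\ge j}\delta_i\le C\mathcal E_j^\alpha\le Cj^{-\gamma}.
\]
Let $M_j$ be the supremum of $\sD_0(\mu_s)$ on $[s_j,s_{j+1}]$. Since $|\nabla w_0|^2\le Cw_0$,
inequality~\eqref{eq:motion} gives
$M_j^2\le\sD_0(\mu_{s_{j+1}})^2+C\delta_j^2+C\delta_jM_j$. Thus $M_j\le M_{j+1}+C\delta_j$. As
$M_j\to0$, summation gives $\sD_0(\mu_s)\le Cs^{-\gamma}$ for large $s$.

Apply Proposition~\ref{prop:extension} to the block $[s-7,s+2]$ with $b=0$ and
$\kappa=Cs^{-\gamma}$. Since $R(\kappa)^2>6\gamma\log s$ for large $s$, this
proves~\eqref{eq:rate}. Interior estimates then give smooth convergence on compact sets.
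\end{proof}

\subsection{Ancient flows and nearby shrinkers}

\begin{theorem}\label{thm:ancient}
Suppose that $\Sigma$ has definite radial form, or that $d=0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let an ancient integral Brakke flow satisfy~\eqref{eq:area}. If one of its blow-downs is
$\sqrt{-t}\,\Gamma$ with multiplicity one, then $\mu_s\to\Gamma$ smoothly on compact sets as
$s\to-\infty$.
\item Every admissible varifold with $\phi=0$ that is sufficiently $\bd$-close to $\Gamma$ equals
$e^B\Gamma_b$ for some $B$ and some critical point $b$ of $e$. In particular, it splits off
$\R^d$ and has Gaussian area $\Theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), put $s_j:=s_0-9j$ and $\mathcal E_j:=\Theta-F(\mu_{s_j})$, which decreases to zero. If
$\mu_{s_j}$ is close to $\Gamma$ and the dissipation $\delta_j$ on $[s_{j+1},s_j]$ is small, then
$\mu_{s_{j+1}}$ is close to $\Gamma$ by~\eqref{eq:motion}. The estimate~\eqref{eq:improvement} is
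two-sided, so again $\mathcal E_j\le C\delta_j^p$. The preceding proof now applies.

For (ii), regard the varifold as a constant block. Then $\delta=0$, so $\sD=0$ and $F=\Theta$ by
Theorem~\ref{thm:improvement}. Let $\kappa\downarrow0$ in Proposition~\ref{prop:extension}.
\end{proof}

\section{Two-dimensional factors and singular sets without gaps}\label{sec:applications}

\subsection{Stable surfaces and the M\"obius shrinker}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
For $m=2$ and $j\ge2$, the weight in~\eqref{eq:radial-form} is at least $|y|^2$, so $Q_j$ is
positive definite. If $E_{1/2}=\mathcal T$, the radial form is therefore definite and
Theorem~\ref{thm:main} applies. Since $\vec H\in E_1$, an element of $E_{1/2}$ orthogonal to
$\mathcal T$ is orthogonal to $\R\vec H\oplus\mathcal T$. It must vanish when $\Sigma$ is
$F$-stable.

It remains to prove $E_{1/2}=\mathcal T$ for the surface~\eqref{eq:mobius}. Its parametrization by
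$\R\times\R/2\pi\mathbb Z$ identifies exactly the pairs $(\sigma,\theta)$ and
$(-\sigma,\theta+\pi)$. The image is an embedded Lagrangian surface, asymptotic to the cone over
the embedded curve $3^{-1/2}(e^{2i\theta},\sqrt2e^{-i\theta})$. Its metric is
\[
 G\bigl(\tfrac12\mathrm d\sigma^2+\mathrm d\theta^2\bigr),\qquad
 G:=4\cosh^2\sigma+2\sinh^2\sigma,
\]
and its Lagrangian angle is $\theta$ up to a constant. Thus $\vec H=G^{-1}J\partial_\theta$ and
$y^\perp=-2G^{-1}J\partial_\theta$. This verifies~\eqref{eq:shrinker} and shows that
$|\vec H|^2\le1/4$.

Put $f=|y|^2/4$, and use $J$ to identify normal fields with one-forms. The cubic form
$h_{ijk}=\langle A_{ij},Je_k\rangle$ is symmetric. The Gauss equation and~\eqref{eq:shrinker} give
\[
 (\Ric+\nabla^2f)_{kl}=\tfrac12\delta_{kl}-h_{ijk}h_{ijl}.
\]
By the Weitzenb\"ock formula, $L_\Sigma=1-\Box$, where
$\Box=\mathrm d\mathrm d^*+\mathrm d^*\mathrm d$ is the Hodge Laplacian for the weight $e^{-f}$.

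Let $\omega$ be an $L^2$ one-form with $\Box\omega=\frac12\omega$. Then $\mathrm d\omega$ and
$\mathrm d^*\omega$ are $L^2$ solutions of the same equation. On two-forms,
$\Box=-\mathcal L+\Delta f$, and $\Delta f=1-|\vec H|^2\ge3/4$. Hence $\mathrm d\omega=0$ and
$\omega=2\,\mathrm d\mathrm d^*\omega$. It suffices to show that $1/2$ has multiplicity four as an
eigenvalue of $-\mathcal L$ on functions.

Separate variables on the double cover. Let $\nu_{k,l}$ be the Sturm--Liouville eigenvalue with
angular frequency $k\ge0$ whose eigenfunction has $l$ zeros in $\sigma$. It is strictly increasing
in each of $k$ and $l$. The eigenfunction has parity $(-1)^l$, so the mode descends to $\Sigma$
exactly when $k+l$ is even. The constant function, the coordinate functions and
$|y|^2-4=3\cosh^2\sigma-6$ show that
\[
 \nu_{0,0}=0,\qquad\nu_{2,0}=\nu_{1,1}=\tfrac12,\qquad\nu_{0,2}=1.
\]
By monotonicity, $\nu_{k,l}>1/2$ whenever $k+l\ge4$. The multiplicity of $1/2$ is thus four, and
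$\dim E_{1/2}\le4=\dim\mathcal T$.
\end{proof}

\subsection{Arbitrary factors}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
A connected set that contains $z$ and another point meets every small parabolic sphere about
$z$. This verifies Definition~\ref{def:gaps} for $d=1$ and proves the second assertion.

For the first assertion, apply Theorem~\ref{thm:ancient}(ii) with $d=0$. It shows that $F$ is
locally constant on the space of nonflat asymptotically conical shrinkers with a given area bound.
This space is separable for $\bd$. The Gaussian density therefore takes only countably many
values on $\mathcal S_d$.

Decompose the given rectifiable set, up to a null set, into countably many measurable pieces. We
may arrange that each piece lies in a $C^1$ submanifold of dimension $d$, and that the Gaussian
density is constant on it. Almost every point of a piece is a Lebesgue density point of that piece
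within its submanifold. At such a point Definition~\ref{def:gaps} holds, and
Theorem~\ref{thm:main} applies.
\end{proof}

\section{Ricci shrinkers with a noncompact factor}\label{sec:ricci}

In this section $(M^n,g,f)$ is a complete Ricci shrinker, normalized by
\[
 \Ric+\nabla^2f=\tfrac12g,\qquad\mathrm R+|\nabla f|^2=f.
\]
Integrals use the probability measure proportional to $e^{-f}\dd V$. Put
$\Delta_f:=\Delta-\nabla_{\nabla f}$, $L:=\Delta_f+2\Rm$ and $\varphi:=f-n/2$, so that
$\Delta_f\varphi=-\varphi$. We use the following known facts.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item One has $|\nabla f|^2\le f$. If $r$ is the distance from a minimum point of $f$, then
$|2\sqrt f-r|\le C(n)$, and balls about that point have volume at most $C(n)r^n$~\cite{CZ10,HM11}.
\item The spectrum of $-\Delta_f$ is discrete, and its nonzero eigenvalues are at least $1/2$.
Eigenfunctions with eigenvalue $1/2$ have parallel gradients and split off Euclidean
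factors~\cite{ChZ17}.
\item For every function $u$, $L\nabla^2u=\nabla^2(\Delta_fu+u)$ and
$\Div_f\nabla^2u=\nabla(\Delta_fu+\frac12u)$. Also $L\Ric=\Ric$; see~\cite{CM25}.
\item On $\Sigma_{\rm FIK}$, the operator $L$ is nonpositive on the tensors in $H^1$ that satisfy
$\Div_fh=0$ and are orthogonal to $\Ric$~\cite{NO25}.
\item $\Sigma_{\rm FIK}$ is isolated among complete four-dimensional Ricci shrinkers in the pointed
Gromov--Hausdorff topology~\cite[Corollary~1.3]{LYZ}.
\end{enumerate}

Following Colding--Minicozzi~\cite{CM25}, we measure the failure to split by the Hessians of
eigenfunctions. The counterpart of Lemma~\ref{lem:radial} is the second identity below.

\begin{lemma}\label{lem:ricci-radial}
If $\Delta_fu=-\lambda u$ and $\int u^2=1$, then
\[
 \int|\nabla^2u|^2=\lambda(\lambda-\tfrac12),\qquad
 \int\varphi|\nabla^2u|^2=(\lambda-1)(\lambda-\tfrac12)\int\varphi u^2.
\]
\end{lemma}

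\begin{proof}
For compactly supported $v$, integration by parts gives
$\int\varphi v^2=2\int v\langle\nabla v,\nabla f\rangle$. Hence, for all $v\in H^1$,
\begin{equation}\label{eq:ricci-moment}
 \int fv^2\le n\int v^2+4\int|\nabla v|^2.
\end{equation}
We have the pointwise identities
\[
 \tfrac12\Delta_fu^2=|\nabla u|^2-\lambda u^2,\qquad
 \tfrac12\Delta_f|\nabla u|^2=|\nabla^2u|^2-(\lambda-\tfrac12)|\nabla u|^2.
\]
Let $\zeta$ be a nonincreasing cutoff equal to one near zero, and put $\zeta_R:=\zeta(f/R)$. By
(R1), $|\Delta_f\zeta_R|\le C$ and $|\Delta_f(\zeta_Rf)|\le C(1+f)$. Testing against $\zeta_R$ and
letting $R\to\infty$ proves the first formula. Then~\eqref{eq:ricci-moment} shows that $fu^2$ and
$f|\nabla u|^2$ are integrable, so we may also test against $\zeta_Rf$. As
$\Delta_f\varphi=-\varphi$, this gives
\[
 \int\varphi|\nabla u|^2=(\lambda-\tfrac12)\int\varphi u^2,\qquad
 \int\varphi|\nabla^2u|^2=(\lambda-1)\int\varphi|\nabla u|^2.\qedhere
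\]
\end{proof}

\begin{theorem}[Splitting of nearby shrinkers]\label{thm:ricci-splitting}
Let $(\Sigma^m,g,f)$ be a complete Ricci shrinker with bounded curvature. Suppose that
\begin{equation}\label{eq:ricci-sign}
 \int_\Sigma\bigl(f-\tfrac m2+j\bigr)|\eta|^2>0
\end{equation}
for every integer $j\ge1$ and every nonzero $L^2$ symmetric tensor $\eta$ with $\Div_f\eta=0$ and
$L\eta=\frac j2\eta$. Let $M_i$ be complete shrinkers, based at minimum points of their potentials,
which converge smoothly to $\Sigma\times\R^d$. Then $M_i$ splits off $\R^d$ for all large $i$.
\end{theorem}

\begin{proof}
By (R1), the weighted measures converge. Cutoffs of $1,x_1,\dots,x_d$ and the min--max principle
show that the first $d$ nonzero eigenvalues of $M_i$ tend to $1/2$. If the conclusion fails, then
by (R2) there are, along a subsequence, eigenfunctions $u_i$ of norm one with eigenvalues
$\lambda_i>1/2$ and $\lambda_i\to1/2$.

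By~\eqref{eq:ricci-moment}, no $L^2$ mass of $u_i$ escapes to infinity. Elliptic estimates give a
subsequential limit $u$ of norm one with eigenvalue $1/2$. Since $\nabla^2u=0$, we have
$\langle\nabla u,\nabla f\rangle=u/2$, and so $\int\varphi u^2=1$. As $\varphi_i\ge-n/2$, Fatou's
lemma gives $\liminf\int\varphi_iu_i^2\ge1$.

Put $h_i:=\nabla^2u_i/\|\nabla^2u_i\|_{L^2}$. By Lemma~\ref{lem:ricci-radial},
\begin{equation}\label{eq:ricci-limsup}
 \limsup_{i\to\infty}\int\varphi_i|h_i|^2
 =\limsup_{i\to\infty}\frac{\lambda_i-1}{\lambda_i}\int\varphi_iu_i^2\le-1.
\end{equation}
In particular, no $L^2$ mass of $h_i$ escapes either. By (R3), $Lh_i=(1-\lambda_i)h_i$ and
$\|\Div_fh_i\|_{L^2}^2=\lambda_i-\frac12$. A subsequence therefore converges smoothly to a tensor
$h$ on $\Sigma\times\R^d$ with
\[
 \int|h|^2=1,\qquad Lh=\tfrac12h,\qquad\Div_fh=0,\qquad\int(\varphi+1)|h|^2\le0.
\]

On components with a Euclidean index, $L$ acts as the nonpositive operator $\Delta_f$. These
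components vanish. Expanding the rest in orthonormal Hermite polynomials gives a finite sum
\[
 h=\sum_{j\ge1}\sum_\alpha P_{j-1,\alpha}\,\eta_{j,\alpha},\qquad
 L\eta_{j,\alpha}=\tfrac j2\eta_{j,\alpha},\qquad\Div_f\eta_{j,\alpha}=0.
\]
On the product, $\varphi=(f_\Sigma-\frac m2)+\frac14(|x|^2-2d)$. The cross terms vanish as in
Lemma~\ref{lem:obstruction}, and~\eqref{eq:hermite} gives
\[
 \int(\varphi+1)|h|^2
 =\sum_{j,\alpha}\int_\Sigma\bigl(f_\Sigma-\tfrac m2+j\bigr)|\eta_{j,\alpha}|^2>0.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FIK}]
Here $m=4$ and $f\ge\mathrm R>0$, so~\eqref{eq:ricci-sign} holds for $j\ge2$. For $j=1$, the tensor
$\eta$ is orthogonal to $\Ric$ by (R3), and hence vanishes by (R4).
Theorem~\ref{thm:ricci-splitting} gives $M_i=\Sigma_i\times\R^d$ for large $i$.

The Euclidean coordinates of $M_i$ subconverge to $d$ eigenfunctions on the limit with parallel
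orthonormal gradients. The shrinker $\Sigma_{\rm FIK}$ is nonflat and asymptotically conical, so it
does not split off a line. These limits are therefore the coordinates of $\R^d$, up to rotation.
Their common zero sets converge smoothly, that is, $\Sigma_i\to\Sigma_{\rm FIK}$. The theorem now
follows from (R5).
\end{proof}

\begingroup\small
\begin{thebibliography}{CIM15}
\bibitem[All72]{All72} W.~K. Allard, On the first variation of a varifold,
\emph{Ann. of Math.} 95 (1972).

\bibitem[Bra78]{Bra78} K.~Brakke, \emph{The motion of a surface by its mean curvature},
Princeton University Press, 1978.

\bibitem[CZ10]{CZ10} H.-D. Cao and D.~Zhou, On complete gradient shrinking Ricci solitons,
\emph{J. Differential Geom.} 85 (2010).

\bibitem[ChZ17]{ChZ17} X.~Cheng and D.~Zhou, Eigenvalues of the drifted Laplacian on complete
metric measure spaces, \emph{Commun. Contemp. Math.} 19 (2017).

\bibitem[CS21]{CS21} O.~Chodosh and F.~Schulze, Uniqueness of asymptotically conical tangent
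flows, \emph{Duke Math. J.} 170 (2021).

\bibitem[CIM15]{CIM15} T.~H. Colding, T.~Ilmanen and W.~P. Minicozzi II, Rigidity of generic
singularities of mean curvature flow, \emph{Publ. Math. IH\'ES} 121 (2015).

\bibitem[CM12]{CM12} T.~H. Colding and W.~P. Minicozzi II, Generic mean curvature flow I:
generic singularities, \emph{Ann. of Math.} 175 (2012).

\bibitem[CM15]{CM15} T.~H. Colding and W.~P. Minicozzi II, Uniqueness of blowups and
\L{}ojasiewicz inequalities, \emph{Ann. of Math.} 182 (2015).

\bibitem[CM23]{CM23} T.~H. Colding and W.~P. Minicozzi II, Regularity of elliptic and parabolic
systems, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).

\bibitem[CM25]{CM25} T.~H. Colding and W.~P. Minicozzi II, Singularities of Ricci flow and
diffeomorphisms, \emph{Publ. Math. IH\'ES} (2025).

\bibitem[Eck00]{Eck00} K.~Ecker, Logarithmic Sobolev inequalities on submanifolds of Euclidean
space, \emph{J. Reine Angew. Math.} 522 (2000).

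\bibitem[FH]{FH} H.~Fang and Y.~Han, Uniqueness of tangent flows in mean curvature flow (I) and
(II), arXiv:2611.22105 and arXiv:2611.36928.

\bibitem[FL]{FL} H.~Fang and Y.~Li, On the rigidity of generalized cylinders, arXiv:2611.33641.

\bibitem[FIK03]{FIK03} M.~Feldman, T.~Ilmanen and D.~Knopf, Rotationally symmetric shrinking and
expanding gradient K\"ahler--Ricci solitons, \emph{J. Differential Geom.} 65 (2003).

\bibitem[Gho]{Gho} S.~Ghosh, Cylindrical tangent flows in mean curvature flow, preprint, 2025.

\bibitem[GK85]{GK85} Y.~Giga and R.~V. Kohn, Asymptotically self-similar blow-up of semilinear
heat equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem[HM11]{HM11} R.~Haslhofer and R.~M\"uller, A compactness theorem for complete Ricci
shrinkers, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[Hui90]{Hui90} G.~Huisken, Asymptotic behavior for singularities of the mean curvature
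flow, \emph{J. Differential Geom.} 31 (1990).

\bibitem[Ilm95]{Ilm95} T.~Ilmanen, Singularities of mean curvature flow of surfaces, 1995,
arXiv:2601.21133.

\bibitem[KT14]{KT14} K.~Kasai and Y.~Tonegawa, A general regularity theory for weak mean
curvature flow, \emph{Calc. Var. Partial Differential Equations} 50 (2014).

\bibitem[LZ24]{LZ24} T.-K. Lee and X.~Zhao, Uniqueness of conical singularities for mean
curvature flows, \emph{J. Funct. Anal.} 286 (2024).

\bibitem[LW09]{LW09} Y.-I. Lee and M.-T. Wang, Hamiltonian stationary shrinkers and expanders for
Lagrangian mean curvature flows, \emph{J. Differential Geom.} 83 (2009).

\bibitem[Li]{Li} Y.~Li, Strong uniqueness of generalized cylindrical tangent flows, arXiv
preprint, November 2026.

\bibitem[LYZ]{LYZ} Y.~Li, L.~Yan and W.~Zhang, On the geometry of asymptotically conical Ricci
shrinkers (I): weighted analysis, arXiv:2610.39814.

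\bibitem[\L oj65]{Loj65} S.~\L{}ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES notes, 1965.

\bibitem[LSS]{LSS} J.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, Neck pinches along the Lagrangian
mean curvature flow of surfaces, preprint, 2022.

\bibitem[NO25]{NO25} K.~Naff and T.~Ozuch, Linear stability of the blowdown Ricci shrinker in 4D,
preprint, 2025.

\bibitem[OAI]{OAI} OpenAI, Uniqueness of tangent flows at the first singular time of embedded
surface mean-curvature flow, preprint, 2026, github.com/openai/math.

\bibitem[Sch14]{Sch14} F.~Schulze, Uniqueness of compact tangent flows in mean curvature flow,
\emph{J. Reine Angew. Math.} 690 (2014).

\bibitem[Sim83]{Sim83} L.~Simon, Asymptotics for a class of non-linear evolution equations, with
applications to geometric problems, \emph{Ann. of Math.} 118 (1983).

\bibitem[Sim93]{Sim93} L.~Simon, Cylindrical tangent cones and the singular set of minimal
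submanifolds, \emph{J. Differential Geom.} 38 (1993).

\bibitem[SWX]{SWX} A.~Sun, Z.~Wang and J.~Xue, Passing through nondegenerate singularities of mean
curvature flows, preprint, 2025.

\bibitem[Ton14]{Ton14} Y.~Tonegawa, A second derivative H\"older estimate for weak mean curvature
flow, \emph{Adv. Calc. Var.} 7 (2014).

\bibitem[Zhu]{Zhu} J.~J. Zhu, \L{}ojasiewicz inequalities, uniqueness and rigidity for cylindrical
self-shrinkers, arXiv:2011.01633.
\end{thebibliography}
\endgroup

\end{document}
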